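\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Flag}{\mathrm{Flag}}
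\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HN}{\mathrm{HN}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\Spd}{\mathrm{Spd}\,}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Subbundles and intersection cohomology of Newton strata]{Moduli of subbundles on the Fargues--Fontaine curve and the intersection cohomology of Newton strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute, in every degree, the \'etale cohomology of the space of flags of subbundles with prescribed ranks and degrees in an arbitrary vector bundle on the Fargues--Fontaine curve. The answer is a sum over certain rearrangements of the Harder--Narasimhan polygon. We deduce closed formulas for the stalks of the intersection complexes of all Harder--Narasimhan strata of $\Bun_n$, and for the intersection cohomology of all closed Newton strata in the Grassmannians attached to a semistable bundle. The results hold for all primes $\ell$ outside an explicit finite set.
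\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and background}$ $

Let $E$ be a finite extension of $\Q_p$ with residue field $\F_q$, let $F$ be an algebraically closed perfectoid field over $\F_q$, and let $X$ be the associated Fargues--Fontaine curve. Vector bundles of rank $n$ on $X$ form a stack $\Bun_n$, and sheaves on this stack make up the automorphic side of the geometric form of the local Langlands correspondence. As a stratified space it is well understood.

\begin{theorem}[Fargues--Fontaine \cite{FF}, Hansen \cite{Han}, Fargues--Scholze \cite{FS}]\label{known}$ $
\begin{enumerate}[label=(\arabic*)]
\item Every vector bundle $\cE$ on $X$ is a direct sum of stable bundles, and is determined by its Harder--Narasimhan (HN) polygon $\HN(\cE)$.
\item The stack $\Bun_n$ is cohomologically smooth of dimension $0$. The stratum $\Bun_n^{\cE}$ of bundles fiberwise isomorphic to $\cE$ is cohomologically smooth of dimension $-d_\cE$, where $d_\cE$ is twice the area between $\HN(\cE)$ and its chord.
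\item The closure of $\Bun_n^{\cB}$ consists of the $\cE$ such that $\HN(\cE)$ lies on or above $\HN(\cB)$ and has the same endpoints.
\end{enumerate}
\end{theorem}

The closures in (3) are singular. Their preimages in $p$-adic flag varieties are the closed Newton strata of \cite{CS,Vie}. For Schubert varieties, the basic measure of singularities is local intersection cohomology, which is given by the Kazhdan--Lusztig polynomials. Our aim is to find the corresponding polynomials for $\Bun_n$.

This is a problem about subbundles. As in \cite{Hong}, a \emph{subbundle} means a locally free subsheaf; we call it \emph{saturated} if the quotient is locally free. A bundle lies in the closure of $\Bun_n^\cB$ exactly when it has a flag of subbundles whose ranks and degrees are the vertices of $\HN(\cB)$. Hong \cite{Hong} determined which bundles occur as subbundles of a given one, and \cite{BFH,CT,HongExt} treat the existence of exact sequences. These results say when certain moduli spaces of bundle maps are nonempty. To understand the singularities we need the whole cohomology of the moduli spaces of flags.

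\subsection{Overview of the results}\label{overview}$ $

Fix an integer $N\geq 1$ and a prime $\ell$ such that
\begin{equation}\label{ell}
\ell\nmid p\prod_{j=1}^{N^2}(q^j-1).
\end{equation}
Let $\Lambda=\Z/\ell^\nu$. Throughout, $n\leq N$.

The \emph{class} of a bundle $\cV$ is $[\cV]=(\rk\cV,\deg\cV)$. A \emph{type} is a sequence $\tau=(v_1,\dots,v_k)$ in $\Z_{\geq0}\times\Z$. We write $n_i$ for the first coordinate of $v_i$, and call $\tau$ \emph{strict} if every $n_i$ is positive. The \emph{marked points} of $\tau$ are
\[(r_i,d_i)=v_1+\dots+v_i\qquad(0\leq i\leq k).\]
For a bundle $\cE$ of class $(r_k,d_k)$ we let $\Flag_\tau(\cE)$ be the moduli space of flags of subbundles
\[0=\cE_0\subset\cE_1\subset\dots\subset\cE_k=\cE,\qquad[\cE_i]=(r_i,d_i).\]
It is a proper diamond over $F$.

Write $\cE$ as a direct sum of stable bundles, and lay their classes end to end in any order, starting at the origin. We call the resulting path $\gamma$ a \emph{rearrangement} of $\HN(\cE)$. The marked points lying on $\gamma$ are its \emph{contact points}.

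\begin{defn}
Let $\Gamma_\tau(\cE)$ be the set of rearrangements of $\HN(\cE)$ which pass through or above every marked point and are concave between any two consecutive contact points. For a rearrangement $\gamma$ we put
\[
a(\gamma)=\text{the area between $\gamma$ and $\HN(\cE)$},\qquad
s(\gamma)=\#\{\text{marked points strictly below }\gamma\}.
\]
\end{defn}

Let $J$ be the product of the automorphism groups of the semistable graded pieces of $\cE$. The contact points cut $\gamma\in\Gamma_\tau(\cE)$ into the HN polygons of bundles $\cG_1,\dots,\cG_t$ with $\cE\simeq\bigoplus\cG_b$. Let $P_\gamma\subset J$ be the parabolic subgroup stabilizing each $\cG_1\oplus\dots\oplus\cG_b$. Let $\chi_\gamma$ be the character $|\det|$ for the action of its Levi quotient on the positive slope part of $\bigoplus_{b<c}\cG_b^\vee\otimes\cG_c$. We put $I_\gamma=\Ind_{P_\gamma}^J\chi_\gamma$, using unnormalized smooth induction over $\Lambda$.

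\begin{theorem}\label{A}
Let $\cE$ be any vector bundle of rank $n$ on $X$, and let $\tau$ be a strict type with endpoint $[\cE]$. For every $m$, the representation $H^m(\Flag_\tau(\cE),\Lambda)$ of $J$ has a filtration with graded pieces
\[
I_\gamma^{\ \oplus\binom{s(\gamma)}{m-2a(\gamma)}},\qquad\gamma\in\Gamma_\tau(\cE).
\]
\end{theorem}

Thus each $\gamma$ contributes $I_\gamma$ times the cohomology of a real torus of dimension $s(\gamma)$, shifted by $2a(\gamma)$. If $d_1,\dots,d_{k-1}$ are sufficiently negative, only $\HN(\cE)$ contributes, and $\Flag_\tau(\cE)$ has the cohomology of $(S^1)^{k-1}$.

For the next two theorems we take $\Lambda=\F_\ell$. Let $\IC_\cB$ be the intersection complex of the closure of $\Bun_n^\cB$, normalized to be $\Lambda$ in degree $0$ on $\Bun_n^\cB$.

\begin{theorem}\label{B}
Let $\cB$ and $\cE$ be vector bundles of rank $n$ and of the same degree. Let $\tau$ be the type whose marked points are the vertices of $\HN(\cB)$. Then the stalk of $\IC_\cB$ at $\cE$ is $R\Gamma(\Flag_\tau(\cE),\Lambda)$. In particular
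\[
\sum_m\big[H^m(\IC_\cB)_\cE\big]\,z^m=\sum_{\gamma\in\Gamma_\tau(\cE)}[I_\gamma]\,z^{2a(\gamma)}(1+z)^{s(\gamma)}.
\]
\end{theorem}

Unlike the classical Kazhdan--Lusztig polynomials, these stalks have terms of odd degree. Figure \ref{fig} shows an example.

\begin{figure}[h]
\begin{tikzpicture}[xscale=1.5,yscale=0.9]
\draw[thick] (0,0)--(1,2)--(2,3)--(3,0);
\draw[thick,dashed] (0,0)--(1,1)--(2,3);
\draw[thick,dotted] (1,1)--(3,0);
\foreach \x/\y in {0/0,1/1,3/0} \node at (\x,\y) {$\bullet$};
\node at (0.55,2.2) {$\HN(\cE)$};
\node at (1.65,1.8) {$\gamma$};
\node at (1.6,0.25) {$\HN(\cB)$};
\end{tikzpicture}
\caption{For $\cB=\cO(1)\oplus\cO(-\frac12)$ and $\cE=\cO(2)\oplus\cO(1)\oplus\cO(-3)$, the path $\HN(\cE)$ contributes $1+z$, and the path $\gamma$ with slopes $1,2,-3$ contributes $z^2$.}\label{fig}
\end{figure}

Now let $\cV$ be semistable of rank $n$ and slope $\mu$, and put $J=\Aut(\cV)$. Fix a closed point $\infty\in X$, and let $\Gr$ be the Grassmannian of $e$-dimensional quotients of $\cV|_\infty$. Taking the kernel in $\cV$ defines $\beta:\Gr\to\Bun_n$. For $\cV=\cO^n$ this Grassmannian is the target of a Hodge--Tate period map. The map $[\Gr/J]\to\Bun_n$ is cohomologically smooth, so $\beta^*\IC_\cB$ is the intersection complex of the closed Newton stratum $\Gr^{\geq\cB}$. We write $IH^*(\Gr^{\geq\cB})$ for its cohomology.

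\begin{theorem}\label{C}
Let $\cB$ have rank $n$ and degree $\deg\cV-e$, and let $\tau$ be as in Theorem \ref{B}. There is a graded $J$-equivariant isomorphism
\[
IH^*(\Gr^{\geq\cB})\simeq\bigoplus_\lambda C^\infty(J/P_\lambda,\Lambda)\otimes H^*\Big((S^1)^{s(\lambda)}\times\prod_{i}\Gr(\lambda_i,\mathbb C^{n_i})\Big)\Big[-2\sum_{i<j}\lambda_i(n_j-\lambda_j)\Big].
\]
Here $\lambda$ runs over the integer sequences with $0\leq\lambda_i\leq n_i$ and $\sum\lambda_i=e$ which satisfy
\[d_i+\lambda_1+\dots+\lambda_i\leq r_i\mu\qquad\text{for all }i.\]
The number of strict inequalities is $s(\lambda)$, and $P_\lambda$ is the stabilizer of a flag of subbundles of slope $\mu$ whose ranks are the $r_i$ for which equality holds.
\end{theorem}

We outline the proof. Intersecting a flag with the HN filtration reduces Theorem \ref{A} to semistable bundles, at the cost of twisting the coefficients by powers of $|\det|$. These twists always point in the same direction. For semistable $\cV$ we enlarge $\Flag_\tau(\cV)$ by allowing the last map $\cE_{k-1}\to\cV$ to have a kernel. The enlarged stack has no compactly supported cohomology, because on each of its strata some scalar automorphism acts on the coefficients by a positive power of $q$. The same positivity removes all but one of the strata with nonzero kernel, and the remaining one accounts for a single circle. For Theorem \ref{B} we repeat the calculation with the slopes in the opposite order, which gives the costalks. The support condition for an intersection complex then becomes Pick's formula.

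Several ingredients come from earlier work. The stack of flags of subsheaves is Laumon's compactification \cite{Lau}. Stratifying bundle maps by their images is the method of \cite{BFH,Hong}, and is also a standard device in Hall algebras. Proposition \ref{green} is a form of Green's formula \cite{Gre}; for saturated flags, compare the geometric lemma of Hamann--Hansen--Scholze \cite{HHS}. The character in Lemma \ref{BC} was determined by Hamann--Imai \cite{HI}. Rearrangements of polygons occur in the extension criteria of \cite{CT,HongExt}. Subbundles of rank one form projectivized Banach--Colmez spaces \cite[\S II.2]{FS}, whose cohomology follows directly from that of Banach--Colmez spaces. On an elliptic curve, the intersection complexes of HN strata were studied by Schiffmann \cite{Sch}. To our knowledge the formulas in Theorems \ref{A}--\ref{C} are new.

We treat only $\GL_n$, and only the intersection complexes with constant coefficients. Some restriction on $\ell$ is needed: if $\ell\mid q-1$, the space of degree $-1$ subbundles of $\cO$ has nonzero $H^2$, contrary to the formula in Theorem \ref{A}. We have not tried to make \eqref{ell} optimal.

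\section{Families of vector bundles on the Fargues--Fontaine curve}

\subsection{Sheaves on stacks of bundles}$ $

All v-stacks are over $\Spd F$ unless we say otherwise. We use the six operations of \cite{ECD}, extended to stacky maps in \cite{GHW}. They apply to all our stacks, which are locally closed in iterated spaces of bundle maps over products of the $\Bun_r$. Sheaves on $\Bun_n^\cE$ are complexes of smooth representations of $J$ \cite[V.2.2]{FS}. Equivariant statements are proved by carrying out the same construction on quotient stacks.

A \emph{stratification} will mean the partition into level sets of an upper semicontinuous function with values in a well-ordered set. It filters $R\Gamma_c$ with graded pieces the $R\Gamma_c$ of the strata, by excision and because $R\Gamma_c$ commutes with increasing unions of open substacks. The HN strata form a stratification in this sense, since only finitely many HN polygons lie below a given one. On each HN stratum the HN filtration exists in families \cite[II.2.19]{FS}.

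Let $\pi$ be a uniformizer of $E$, with $|\pi|=q^{-1}$. For a family of bundles $\cV$ over a v-stack $Z$, the line bundle $\det\cV$ defines an $E^\times$-torsor on $Z$. We write $|\cV|$ for the associated rank one $\Lambda$-local system, on which an automorphism $g$ of $\cV$ acts by $|\det g|$. For classes $v=(r,d)$ and $w=(r',d')$ we put $\langle v,w\rangle=rd'-dr'$, so that
\[
\deg(\cV^\vee\otimes\cW)=\langle[\cV],[\cW]\rangle,\qquad|\cV^\vee\otimes\cW|=|\cV|^{-\rk\cW}\otimes|\cW|^{\rk\cV}.
\]

\begin{lemma}\label{weight}
Suppose that an automorphism of the identity map of a stack $Z$ acts on a local system $L$ by $q^w$, where $0<w\leq N^2$. Then $R\Gamma_c(Z,L)=0$.
\end{lemma}

\begin{proof}
The automorphism becomes trivial after composing with $Z\to\Spd F$, so it acts trivially on $R\Gamma_c(Z,L)$. It also acts by $q^w$, and $q^w-1$ is a unit by \eqref{ell}.
\end{proof}

\subsection{Banach--Colmez spaces}$ $

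A family of bundles is \emph{positive} if all its slopes at all geometric points are positive. We write $\BC(\cP)$ for the space of sections of $\cP$.

\begin{lemma}\label{BC}
Let $\cP$ be a positive family of degree $d$ over $Z$, and let $f:Y\to Z$ be a torsor under $\BC(\cP)$. Then $Rf_!\Lambda\simeq|\cP|[-2d]$.
\end{lemma}

\begin{proof}
The map $f$ is cohomologically smooth of dimension $d$, and $f^*$ is fully faithful \cite[II.3.5, V.2.1]{FS}. The second fact implies that every sheaf on $[Z/\BC(\cP)]$ comes from $Z$, so we may assume that the torsor is trivial. By translation, $f^!\Lambda$ is then pulled back from $Z$. Since $Rf_!f^!\Lambda=\Lambda$, we get $Rf_!\Lambda=L_\cP[-2d]$ for a rank one local system $L_\cP$.

It remains to treat the universal family over the positive locus in the degree $d$ component of $\Bun_r$. The semistable stratum is the classifying stack of some $\GL_a(D)$, and every character of this group factors through the reduced norm. Hence on that stratum $L_\cP\simeq\psi_{r,d}\circ\det$ for a character $\psi_{r,d}$ of $E^\times$. This isomorphism extends over the other strata, because by Theorem \ref{known}(2) the local cohomology of a local system along them lies in degrees $\geq2$.

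We have $L_{\cP\oplus\cO(1)}=L_\cP\otimes L_{\cO(1)}$. Restricting to automorphisms of each summand gives $\psi_{r,d}=\psi_{r+1,d+1}=\psi_{1,1}$. Finally, $\BC(\cO(1))$ is the perfection of the Lubin--Tate open disc. The group $\cO_E^\times$ acts through automorphisms of the disc, hence trivially on $H^2_c$. Pullback by $\pi$ multiplies $H^2_c$ by $q$. As $g$ acts by $(g^{-1})^*$, we obtain $\psi_{1,1}=|\cdot|$.
\end{proof}

\begin{lemma}\label{picard}
Let $\cN^0\to\cN^1$ be a map of families of bundles over a stack $Z$ with quasicompact underlying space. Suppose that it is generically surjective at each geometric point of $Z$. Let $f:Y\to Z$ be the stack of $\cN^0$-torsors on the curve together with a trivialization of the induced $\cN^1$-torsor. Then
\[Rf_!\Lambda\simeq|\cN^0|^{-1}\otimes|\cN^1|\,[2\deg\cN^0-2\deg\cN^1].\]
\end{lemma}

\begin{proof}
The stack $Y$ depends on the complex $[\cN^0\to\cN^1]$ only up to quasi-isomorphism. Choose $m>0$ such that $\cP^0=\cN^0(m)^{\oplus2}$ is positive. Two sections of $\cO(m)$ without common zero give a saturated embedding $\cN^0\subset\cP^0$. Pushing out, we get a quasi-isomorphic complex of bundles $[\cP^0\to\cP^1]$. Its differential is generically surjective, so $\cP^1$ is positive too.

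Torsors under $\cP^0$ are trivial locally on the base \cite[II.3.4]{FS}. Thus $Y=[\BC(\cP^1)/\BC(\cP^0)]$. The claim follows from the projection formula and Lemma \ref{BC}, applied to $\BC(\cP^1)\to Y$ and to $\BC(\cP^1)\to Z$.
\end{proof}

\subsection{Moduli of subbundles}$ $

For a type $\tau$, let $\cL_\tau$ be the stack of chains of bundles $\cE_1\to\dots\to\cE_k$ with $[\cE_i]=(r_i,d_i)$ whose maps are injective at every geometric point of the base. Let $\pi_\tau:\cL_\tau\to\Bun_{r_k}$ send a chain to $\cE_k$. Its fiber at $\cE$ is $\Flag_\tau(\cE)$. We allow types which are not strict.

\begin{lemma}\label{proper}
The map $\pi_\tau$ is proper, representable in spatial diamonds, and locally of finite $\mathrm{dim.trg}$.
\end{lemma}

\begin{proof}
By induction it suffices to treat the space $Q$ of subbundles $\cE'\subset\cE$ of class $(r,d)$, with $r>0$. Taking determinants gives a map
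\[Q\to\big(\BC(\wedge^r\cE\otimes\cO(-d))\smallsetminus\{0\}\big)/E^\times.\]
The target has the required properties over the base \cite[II.2.16]{FS}. Take an affinoid perfectoid point of it, that is, a fiberwise nonzero map $L\to\wedge^r\cE$ from a line bundle.

Since $\cE^\vee(m)$ is globally generated for large $m$, we can locally find $u:\cE\to\cW=\cO(m)^{\oplus r}$ such that $L\to\det\cW$ is fiberwise nonzero. Let $D$ be the divisor of this last map. Contracting $L\to\wedge^r\cE$ with $\wedge^{r-1}u$ gives $w:\cW\to\cE(D)$.

If $\cE'$ is a subbundle with determinant $L\to\wedge^r\cE$, then $u$ identifies it with a full rank subbundle $\cW'\subset\cW$ with determinant divisor $D$. By Cramer's rule, its embedding in $\cE$ is $w|_{\cW'}$. Such subbundles $\cW'$ form a Schubert variety in the Beilinson--Drinfeld Grassmannian, which has the required properties \cite[VI.2.7]{FS}. The fiber of $Q$ is cut out in it by three conditions: $w(\cW')\subset\cE$, the composite $uw|_{\cW'}$ is the inclusion, and $\wedge^rw|_{\cW'}$ is the given map $L\to\wedge^r\cE$. The first is closed by \cite[Lemma 19.1.4]{SW}. The others are closed because spaces of sections are separated.
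\end{proof}

\begin{lemma}\label{kernel}
Let $f:\cV\to\cW$ be a map of families of bundles. The class of the fiberwise kernel of $f$ is upper semicontinuous for the lexicographic order. On each level set, the fiberwise kernels form a saturated subbundle of $\cV$. If the slopes of $\cW$ are bounded above, the level sets form a stratification. This stratification is finite if the slopes of $\cV$ are also bounded above.
\end{lemma}

\begin{proof}
The locus where the kernel has rank $>r$ is the zero locus of an exterior power of $f$, so it is closed. Let $Q_{r,d}$ be the space of subbundles of $\cV$ of class $(r,d)$ killed by $f$. It is proper over the base by Lemma \ref{proper}, so its image is closed. For $r>0$, a bundle of rank $r$ has a subbundle of class $(r,d)$ exactly when its degree is at least $d$. This proves semicontinuity.

Over the level set of $(r,d)$, the proper map from $Q_{r,d}$ is bijective on geometric points, hence an isomorphism \cite[Lemma 12.5]{ECD}. The universal subbundle is saturated because it is so fiberwise. Finally, the slopes of $\cW$ bound the degree of the image from above, and those of $\cV$ bound the degree of the kernel from above.
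\end{proof}

\section{Cohomology of the moduli of subbundles}

\subsection{Twisted coefficients and the primary reduction}$ $

For $y=(y_1,\dots,y_k)\in\Z^k$ we consider the local system
\[
\Lambda_y=\bigotimes_{i=1}^k\big(|\cE_i|\otimes|\cE_{i-1}|^{-1}\big)^{-y_i}
\]
on $\cL_\tau$. Multiplication by $\pi$ on the whole chain acts on it by $q^{\sum n_iy_i}$. We call $y$ \emph{dominant} if
\[y_1\geq\dots\geq y_k\qquad\text{and}\qquad y_1-y_k+r_k\leq N.\]

Let $\tau'$ and $\tau''$ be types of length $k$ with termwise sum $\tau$. We let $\cL_{\tau',\tau''}$ be the stack of short exact sequences of chains
\[0\to\cK_\bullet\to\cE_\bullet\to\cG_\bullet\to0,\qquad\cK_\bullet\in\cL_{\tau'},\quad\cG_\bullet\in\cL_{\tau''}.\]
The middle term then lies in $\cL_\tau$. Conversely, consider a chain $\cE_\bullet\in\cL_\tau$ with a saturated subbundle $\cK\subset\cE_k$. Lemma \ref{kernel}, applied to the maps $\cE_i\to\cE_k/\cK$, divides the stack of such pairs into the locally closed pieces $\cL_{\tau',\tau''}$, where $\cK_i=\cK\cap\cE_i$.

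\begin{prop}\label{green}
Let $\rho:\cL_{\tau',\tau''}\to\cL_{\tau'}\times\cL_{\tau''}$ be the projection. Over any part of the target where the HN polygons of all $\cK_i$ and $\cG_i$ are bounded, we have
\[
R\rho_!\Lambda_y\simeq\Lambda_{y'}\boxtimes\Lambda_{y''}\Big[2\sum_{i\leq j}\langle v_j'',v_i'\rangle\Big],
\qquad y_i'=y_i+\sum_{j\geq i}n_j'',\qquad y_j''=y_j-\sum_{i\leq j}n_i'.
\]
If $y$ is dominant, so are $y'$ and $y''$.
\end{prop}

\begin{proof}
An extension of chains consists of an extension of $\cG_i$ by $\cK_i$ for each $i$, together with identifications of the two resulting extensions of $\cG_i$ by $\cK_{i+1}$. So $\rho$ is the map of Lemma \ref{picard} for the complex
\begin{equation}\label{complex}
\bigoplus_{i=1}^k\cG_i^\vee\otimes\cK_i\longrightarrow\bigoplus_{i=1}^{k-1}\cG_i^\vee\otimes\cK_{i+1},\qquad(f_i)\mapsto(f_{i+1}|_{\cG_i}-f_i).
\end{equation}
That lemma used quasicompactness only to bound slopes. The differential is generically surjective, because over the function field any map on $\cG_i$ extends to $\cG_{i+1}$. As a virtual bundle, \eqref{complex} equals
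\[\sum_{i\leq j}(\cG_j-\cG_{j-1})^\vee\otimes(\cK_i-\cK_{i-1}).\]
Also $\Lambda_y$ is the pullback of $\Lambda_y\boxtimes\Lambda_y$. This gives the formula, and the assertion about dominance can be read off from it.
\end{proof}

Let $\cV_1,\dots,\cV_m$ be semistable bundles on $X$. Let $\cM(\cV_\bullet)$ be the stack of bundles with an increasing filtration by saturated subbundles whose $j$-th graded piece is identified with $\cV_j$. Put
\[
C_\tau(\cV_\bullet,y)=R\Gamma_c\big(\cM(\cV_\bullet)\times_{\Bun_n}\cL_\tau,\Lambda_y\big).
\]
This is a complex of representations of $\prod\Aut(\cV_j)$.

\begin{prop}\label{matrix}
The complex $C_\tau(\cV_\bullet,y)$ has a finite filtration indexed by matrices $(v_{ij})$ over $\Z_{\geq0}\times\Z$ with row sums $v_i$ and column sums $[\cV_j]$. If $\tau_j$ denotes the $j$-th column and $n_{ij}$ the rank of $v_{ij}$, the corresponding graded piece is
\[
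\bigotimes_jR\Gamma\big(\Flag_{\tau_j}(\cV_j),\Lambda_{(y_{1j},\dots,y_{kj})}\big)\,[2D],
\]
where
\begin{equation}\label{yD}
y_{ij}=y_i+\sum_{i'\geq i,\,j'>j}n_{i'j'}-\sum_{i'\leq i,\,j'<j}n_{i'j'},\qquad
D=\sum_{i\leq i',\,j<j'}\langle v_{i'j'},v_{ij}\rangle.
\end{equation}
If $y$ is dominant, each column of $(y_{ij})$ is dominant.
\end{prop}

\begin{proof}
Apply Lemma \ref{kernel} and Proposition \ref{green} with $\cK=\cV_1$, and use induction on $m$. All slopes which occur are bounded above by the largest slope of the $\cV_j$. By Lemma \ref{proper}, we have $R\Gamma_c=R\Gamma$ on flag spaces.
\end{proof}

We record that
\begin{equation}\label{gap}
y_{ij}-y_{i+1,j}=y_i-y_{i+1}+\sum_{j'>j}n_{ij'}+\sum_{j'<j}n_{i+1,j'}.
\end{equation}

Suppose that the slopes of the $\cV_j$ are strictly decreasing, and put $\cE=\bigoplus\cV_j$. Then $\cM(\cV_\bullet)$ is the classifying stack of the unipotent part of the automorphism group of $\cE$. Every sheaf on it is constant \cite[V.2.2]{FS}. By proper base change and the projection formula,
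\begin{equation}\label{stalk}
C_\tau(\cV_\bullet,y)\simeq R\Gamma(\Flag_\tau(\cE),\Lambda_y)\otimes R\Gamma_c(\cM(\cV_\bullet),\Lambda).
\end{equation}
The last factor is invertible; it is the case $k=1$, $y=0$ of Proposition \ref{matrix}.

\subsection{The semistable case}$ $

We first compute the cohomology of the stacks $\cL_\tau$ themselves.

\begin{lemma}\label{total}
Let $\tau$ be strict with $r_k\leq N$. Then $R\Gamma_c(\cL_\tau,\Lambda)$ is $\Lambda\oplus\Lambda[1]$ if $k=1$, and is zero if $k\geq2$.
\end{lemma}

\begin{proof}
Suppose that $k\geq2$. The saturation $\cK$ of $\cE_1$ in $\cE_k$ is the kernel of $\cE_k\to\wedge^{n_1+1}\cE_k\otimes(\det\cE_1)^{-1}$, and its degree is at least $d_1$. By Lemma \ref{kernel}, the stack $\cL_\tau$ is therefore stratified by the $\cL_{\tau',\tau''}$ with $n'_1=n_1$ and $n_i'=0$ for $i>1$. By Proposition \ref{green}, multiplication by $\pi$ on $\cK_\bullet$ acts on $R\rho_!\Lambda$ by $q^{n_1(r_k-n_1)}$. So every stratum contributes zero, by Lemma \ref{weight}.

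If $k=1$, then $\cL_\tau$ is a component of $\Bun_{n_1}$. The same argument, with $\cK$ the first step of the HN filtration, removes the unstable strata. What remains is the classifying stack of $J=\GL_a(D)$. As $J$ is unimodular, its $R\Gamma_c$ is the smooth homology of $J$ (see \cite[\S4.2]{HKW}).

The kernel $J^0$ of $|\det|$ acts on the building with a simplex as strict fundamental domain. The stabilizers are parahoric subgroups, whose pro-orders are prime to $\ell$ by \eqref{ell}. Hence $J^0$ has the homology of a point, and $J$ has the homology of $J/J^0=\Z$.
\end{proof}

Let $\cV$ be semistable of rank $n$ and slope $\mu$, and let $\tau$ be any type with endpoint $[\cV]$. Its \emph{deficits} are the numbers $h_i=r_i\mu-d_i$. If one of them is negative, then $\Flag_\tau(\cV)$ is empty. The following is the key step of the paper.

\begin{prop}\label{key}
Suppose that $y$ is dominant and that all $h_i$ are nonnegative.
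\begin{enumerate}[label=(\arabic*)]
\item If $h_i>0$ and $y_i>y_{i+1}$ for some $i$, then $R\Gamma(\Flag_\tau(\cV),\Lambda_y)=0$.
\item Suppose that $h_i>0$ implies both $y_i=y_{i+1}$ and $n_i>0$. Then
\[H^*(\Flag_\tau(\cV),\Lambda_y)\simeq\Ind_P^{\Aut(\cV)}(\chi)\otimes(\Lambda\oplus\Lambda[-1])^{\otimes s}.\]
Here $s=\#\{i:h_i>0\}$, and $P$ is the stabilizer of a flag of subbundles of slope $\mu$ whose ranks are the $r_i$ with $h_i=0$. On the graded piece of this flag which covers the interval $[r_{i-1},r_i]$, the character $\chi$ is $|\det|^{-y_i}$.
\end{enumerate}
\end{prop}

The proof is by induction on $n$, and uses the following consequence of part (1) in smaller rank.

\begin{lemma}\label{torsion}
Assume Proposition \ref{key}(1) in ranks at most $r$. Let $\cG$ be any bundle of rank $r$, let $\tau$ have endpoint $[\cG]$, and let $y$ be dominant. Suppose that for some $0<c<k$ we have $r_c=r$, $d_c\neq d_k$ and $y_c>y_{c+1}$. Then $R\Gamma(\Flag_\tau(\cG),\Lambda_y)=0$.
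\end{lemma}

\begin{proof}
Apply Proposition \ref{matrix} and \eqref{stalk} to the semistable graded pieces of $\cG$. In each column, the $c$-th marked point has full rank. So the $c$-th deficits of the columns add up to $d_k-d_c$, and one of them is nonzero. If it is negative, the flag space of that column is empty. If it is positive, its cohomology vanishes by \eqref{gap} and Proposition \ref{key}(1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We use induction on $n$, and for fixed $n$ on $k$. The case $k=1$ is trivial.

\smallskip\noindent\emph{Step 1: reduction to positive deficits.}
Suppose that $h_i=0$ for some $0<i<k$. Then $\cE_i$ is a direct summand of $\cV$, and the possible $\cE_i$ form a profinite Grassmannian homogeneous under $\Aut(\cV)$. The fiber of $\Flag_\tau(\cV)$ over $\cE_i$ is
\[\Flag_{(v_1,\dots,v_i)}(\cE_i)\times\Flag_{(v_{i+1},\dots,v_k)}(\cV/\cE_i).\]
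Both assertions then follow by induction.

So assume that $h_i>0$ for all $0<i<k$. Adding a constant to $y$ only twists the answer by a character, so we also assume $y_k=0$. We must show that the cohomology vanishes if $y\neq0$, and that it is $(\Lambda\oplus\Lambda[-1])^{\otimes(k-1)}$ with trivial action if $y=0$ and $n_1,\dots,n_{k-1}>0$.

Let $\cH$ be the stack of pairs $(\cE_\bullet,\varphi)$, where $\cE_\bullet\in\cL_{(v_1,\dots,v_{k-1})}$ and $\varphi:\cE_{k-1}\to\cV$ is an arbitrary map. It contains $\Flag_\tau(\cV)$ as an open substack. Since $y_k=0$, the sheaf $\Lambda_y$ extends to $\cH$ as the pullback of $\Lambda_{(y_1,\dots,y_{k-1})}$.

\smallskip\noindent\emph{Step 2: $R\Gamma_c(\cH,\Lambda_y)=0$.}
Stratify $\cH$ by the HN polygon of $\cE_{k-1}$. On a stratum, let $\cK\subset\cE_{k-1}$ be the part with slopes $\geq\mu$, and let $\cG$ be the quotient. As $h_{k-1}>0$, we have $\cG\neq0$, and so $\rk\cK<n$. Refine the stratification by the types $\tau',\tau''$ of the induced chains $\cK_\bullet,\cG_\bullet$.

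Map a refined stratum to the stack of triples $(\cK_\bullet,\varphi|_\cK,\cG_\bullet)$. This map is the composite of a torsor under $\BC(\cG^\vee\otimes\cV)$ and a base change of $\rho$, and $\cG^\vee\otimes\cV$ is positive. By Lemma \ref{BC} and Proposition \ref{green}, the compactly supported direct image of $\Lambda_y$ is a shifted rank one local system. Multiplication by $\pi$ on $\cG_\bullet$ acts on it by $q^w$, where
\[w=\sum_jn_j''\,(y_j''+n).\]
We have $0<n-\rk\cK\leq y_j''+n\leq y_1+n\leq N$. Hence $0<w\leq N^2$, and Lemma \ref{weight} applies.

\smallskip\noindent\emph{Step 3: the strata with nonzero kernel.}
Now stratify $\cH$ instead by the types $\tau',\tau''$ of the chains $\cK_i=\ker(\varphi|_{\cE_i})$ and $\cG_i=\varphi(\cE_i)$, using Lemma \ref{kernel}. The stratum with $\cK_\bullet=0$ is $\Flag_\tau(\cV)$. In general a stratum is the base change of $\rho$ to $\cL_{\tau'}\times Y$, where $Y$ is the space of flags $\cG_1\subset\dots\subset\cG_{k-1}\subset\cV$.

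Consider a stratum with $\cK_\bullet\neq0$ and nonzero $R\Gamma_c$. Let $c+1$ be the first index with $\cK_{c+1}\neq0$, so that $0\leq c\leq k-2$. All $y_i'$ lie in $[0,N]$. Lemma \ref{weight}, applied to multiplication by $\pi$ on $\cK_\bullet$, gives $\sum n_i'y_i'=0$. In particular $y'_{c+1}=0$, which means that
\[y_{c+1}=0\qquad\text{and}\qquad n_j''=0\quad\text{for }j>c.\]
So $\cG_c$ and $\cG_{k-1}$ have the same rank, which is less than $n$.

We claim that $\cG_c=\cG_{k-1}$. This is clear if $c=0$. If $c>0$, then $y''$ is dominant and
\[y_c''-y_{c+1}''=y_c-y_{c+1}+n'_{c+1}>0.\]
If the degrees of $\cG_c$ and $\cG_{k-1}$ were different, Lemma \ref{torsion} would show that $\Lambda_{y''}$ has no cohomology on the fibers of the map from $Y$ which remembers only $\cG_{k-1}\subset\cV$. The stratum would then contribute zero. This proves the claim.

Since $\cK_i=0$ for $i\leq c$ and $\cG_i$ is constant for $i\geq c$, the complex \eqref{complex} is acyclic. The stratum is therefore the product
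\begin{equation}\label{survivor}
\cL_{(v_{c+1},\dots,v_{k-1})}\times\Flag_{(v_1,\dots,v_c,\,v_{c+1}+\dots+v_k)}(\cV),
\end{equation}
and the sheaf on it is $\Lambda\boxtimes\Lambda_{(y_1,\dots,y_c,0)}$.

\smallskip\noindent\emph{Step 4: conclusion.}
Suppose that $y\neq0$. Then $y_1>0$, so $c\geq1$, and the second factor of \eqref{survivor} has no cohomology by induction on $k$. So no stratum with nonzero kernel contributes, and Step 2 gives (1).

Suppose that $y=0$ and $n_1,\dots,n_{k-1}>0$. By Lemma \ref{total}, only the stratum \eqref{survivor} with $c=k-2$ contributes. Step 2 and excision give
\[
R\Gamma(\Flag_\tau(\cV),\Lambda)\simeq(\Lambda\oplus\Lambda[1])\otimes R\Gamma\big(\Flag_{(v_1,\dots,v_{k-2},\,v_{k-1}+v_k)}(\cV),\Lambda\big)[-1].
\]
The group $\Aut(\cV)$ acts trivially on the first factor. Now (2) follows by induction on $k$.
\end{proof}

\subsection{From matrices to polygons}$ $

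Let $\cV_1,\dots,\cV_m$ be semistable bundles with distinct slopes $\mu_1,\dots,\mu_m$, listed in any order, and put $\cE=\bigoplus\cV_j$. A segment of slope $\mu_j$ has \emph{index} $j$. Let $\Gamma_\tau(\cV_\bullet)$ be the set of rearrangements of $\HN(\cE)$ which pass through or above every marked point, and along which the index is weakly increasing between consecutive contact points. If the slopes are decreasing, this is $\Gamma_\tau(\cE)$.

\begin{prop}\label{paths}
Let $\tau$ be strict and $y=0$. The nonzero graded pieces in Proposition \ref{matrix} correspond bijectively to the paths $\gamma\in\Gamma_\tau(\cV_\bullet)$. Under this bijection, $n_{ij}$ is the length of the part of $[r_{i-1},r_i]$ on which $\gamma$ has slope $\mu_j$. Every column satisfies the hypothesis of Proposition \ref{key}(2), the total number of positive deficits is $s(\gamma)$, and
\[
D=\sum\langle\sigma',\sigma\rangle.
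\]
The sum is over pairs of stable segments of $\gamma$ such that $\sigma$ precedes $\sigma'$ and has smaller index.
\end{prop}

\begin{proof}
Fix a matrix with nonzero graded piece. Let $(r_{ij},d_{ij})$ be the marked points of the $j$-th column, and let $h_{ij}=r_{ij}\mu_j-d_{ij}\geq0$ be its deficits. As $\tau$ is strict, each row has a first index $f_i$ and a last index $l_i$ with $n_{ij}>0$. By \eqref{gap} and Proposition \ref{key}(1),
\begin{equation}\label{interval}
h_{ij}>0\quad\Longrightarrow\quad y_{ij}=y_{i+1,j}\quad\Longleftrightarrow\quad l_i\leq j\leq f_{i+1}.
\end{equation}

Suppose that $h_{ij}>0$ with $j>l_i$. Then $n_{ij}=0$. Since the flag space of the column is nonempty, $v_{ij}$ has nonnegative degree, and so $h_{i-1,j}\geq h_{ij}>0$. This forces $i>1$, and \eqref{interval} gives $j\leq f_i\leq l_i$, a contradiction. Hence
\begin{equation}\label{last}
h_{ij}=0\quad\text{unless }j=l_i.
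\end{equation}

Let $\gamma$ be the path made of the vectors $n_{ij}(1,\mu_j)$ in lexicographic order of $(i,j)$. Its height above $(r_i,d_i)$ is $\sum_jh_{ij}=h_{i,l_i}$. So $\gamma$ determines the matrix. By \eqref{interval}, its index can drop only at a contact point.

To see that $\gamma$ is a rearrangement, we must check that $r_{ij}\mu_j\in\Z$ whenever the vector $(i,j)$ ends a maximal segment of slope $\mu_j$. This is clear if $h_{ij}=0$. Otherwise $j=l_i<f_{i+1}$, and then $r_{ij}=r_{i+1,j}$ and $h_{i+1,j}=0$. Thus $\gamma\in\Gamma_\tau(\cV_\bullet)$.

Conversely, given $\gamma\in\Gamma_\tau(\cV_\bullet)$, define $n_{ij}$ as in the statement. Define $h_{ij}$ by \eqref{last}, with $h_{i,l_i}$ the height of $\gamma$ above $(r_i,d_i)$. For $j\neq l_i$, the part of $\gamma$ of slope $\mu_j$ over $[0,r_i]$ consists of whole stable segments, so $d_{ij}=r_{ij}\mu_j$ is an integer. Then $d_{i,l_i}$ is an integer too, as $\sum_jd_{ij}=d_i$. In the resulting matrix, $h_{ij}>0$ implies $n_{ij}>0$ and $l_i=j\leq f_{i+1}$. So Proposition \ref{key}(2) applies to each column, and the graded piece is nonzero.

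Finally, for fixed ranks $D$ is linear in the degrees, and the coefficient of the degree of $v_{ij}$ is $y_{ij}$. That degree is $n_{ij}\mu_j+h_{i-1,j}-h_{ij}$. The deficits therefore contribute $\sum h_{ij}(y_{i+1,j}-y_{ij})$ to $D$, which is zero by \eqref{interval}. So $D$ can be computed with $n_{ij}(1,\mu_j)$ in place of $v_{ij}$. This is the stated formula.
\end{proof}

Exchanging two adjacent segments of a path sweeps out a parallelogram. Hence
\begin{equation}\label{area}
a(\gamma)=\sum\langle\sigma,\sigma'\rangle,
\end{equation}
summed over the pairs of stable segments of $\gamma$ such that $\sigma$ precedes $\sigma'$ and has smaller slope.

\begin{lemma}\label{nohom}
If $\gamma\neq\gamma'$ in $\Gamma_\tau(\cE)$, then $\Hom_J(I_\gamma,I_{\gamma'})=0$.
\end{lemma}

\begin{proof}
Order the stable summands of each slope as they occur along $\gamma$. This gives a minimal parabolic $B=TU\subset P_\gamma$, where $T$ has one factor $D_\sigma^\times$ for each stable segment $\sigma$. We have $I_\gamma\subset\Ind_B^J\chi_\gamma$.

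Fix $\sigma$. Let $e_<$, $e_=$ and $e_>$ be the total ranks of the earlier segments of smaller, equal and larger slope. Let $R_=$ and $R_>$ be the total ranks of all other segments of equal and of larger slope. On $D_\sigma^\times$ the character $\chi_\gamma$ is $|\det|^{e_<-(R_>-e_>)}$, and the modulus character $\delta_B$ is $|\det|^{R_=-2e_=}$. So the exponent of $\chi_\gamma\delta_B^{-1/2}$ on $D_\sigma^\times$ is
\[(e_<+e_=+e_>)-R_>-\tfrac12R_=.\]
This is the abscissa at which $\sigma$ starts, plus a constant depending only on its slope.

The Weyl group of $J$ permutes the segments of each slope, and $\gamma$ is determined by the starting abscissas of its segments of each slope. These abscissas lie in $[0,N)$, so by \eqref{ell} the corresponding powers of $q$ are distinct modulo $\ell$. By the geometric lemma of Bernstein--Zelevinsky (see \cite{Vig} for these coefficients), the Jacquet module $(\Ind_B^J\chi_\gamma)_U$ is therefore filtered by characters which all differ from $\chi_{\gamma'}$ modulo $\ell$. The Jacquet functor is exact, and so Frobenius reciprocity gives $\Hom_J(I_\gamma,\Ind_B^J\chi_{\gamma'})=0$.
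\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\cV_1,\dots,\cV_m$ be the semistable graded pieces of $\cE$, in order of decreasing slope. By Propositions \ref{matrix} and \ref{paths} and by \eqref{stalk}, the complex $R\Gamma(\Flag_\tau(\cE),\Lambda)$ has a finite filtration with one nonzero graded piece for each $\gamma\in\Gamma_\tau(\cE)$. To identify this piece we divide by $R\Gamma_c(\cM(\cV_\bullet),\Lambda)$.

That complex has shift $2D_0$ with $D_0=\sum_{j<j'}\langle[\cV_{j'}],[\cV_j]\rangle$. By Proposition \ref{paths} and \eqref{area}, we have $D-D_0=-a(\gamma)$. After the division, the exponent of $|\det|$ on the block containing $(i,j)$ is
\[
\sum_{j'>j}\rk\cV_{j'}-\sum_{j'<j}\rk\cV_{j'}-y_{ij}=\sum_{i'<i,\,j'>j}n_{i'j'}-\sum_{i'>i,\,j'<j}n_{i'j'}.
\]
This is the rank of the earlier part of $\gamma$ of smaller slope, minus the rank of the later part of larger slope. It is the exponent of $\chi_\gamma$.

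By \eqref{last} and concavity, the flag in $\cV_j$ given by the indices with $h_{ij}=0$ is the one cut out by the contact points. So by Proposition \ref{key}(2) the piece has cohomology
\[I_\gamma\otimes(\Lambda\oplus\Lambda[-1])^{\otimes s(\gamma)}[-2a(\gamma)].\]
All differentials in the spectral sequence of the filtration vanish by Lemma \ref{nohom}.
\end{proof}

\section{Intersection cohomology of Newton strata}

From now on $\Lambda=\F_\ell$. We put $\cA_\tau=R\pi_{\tau*}\Lambda$. By Lemma \ref{proper}, its stalk at $\cE$ is $R\Gamma(\Flag_\tau(\cE),\Lambda)$.

\subsection{The stalks of the intersection complexes}$ $

Let $i_\cE$ be the inclusion of $\Bun_n^\cE$. In the closure of $\Bun_n^\cB$ this stratum has codimension $d_\cE-d_\cB$. So $\IC_\cB$ is the unique complex supported on the closure which restricts to $\Lambda$ on $\Bun_n^\cB$ and satisfies
\begin{equation}\label{ICcond}
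i_\cE^*\IC_\cB\in D^{<d_\cE-d_\cB},\qquad i_\cE^!\IC_\cB\in D^{>d_\cE-d_\cB}
\end{equation}
on every other stratum of the closure. We compute costalks by the following consequence of the results of Fargues--Scholze.

\begin{lemma}\label{costalk}
Let $\cE=\bigoplus\cV_j$, where the $\cV_j$ are semistable with strictly \emph{increasing} slopes, and let $\tau$ be strict. Then $i_\cE^!\cA_\tau$ and $C_\tau(\cV_\bullet,0)$ have nonzero cohomology in the same degrees.
\end{lemma}

\begin{proof}
We may work over $\Spd\overline\F_q$ by \cite[V.2.3]{FS}. The space $\cM=\cM(\cV_\bullet)$ is the local chart $\widetilde{\cM}_b$ of \cite[\S V.3]{FS}. For a small open pro-$p$ subgroup $K\subset J$, the map $g:\cM/K\to\Bun_n$ is cohomologically smooth of relative dimension $d_\cE$ \cite[V.3.7]{FS}. The cohomology of any sheaf on $\cM/K$ is the $K$-invariant part of its stalk at the split filtration \cite[V.4.2]{FS}. Writing $\mathbb D$ for Verdier duality, we get
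\[
\big(C_\tau(\cV_\bullet,0)^K\big)^\vee=R\Gamma(\cM/K,g^!\mathbb D\cA_\tau)\simeq(i_\cE^*\mathbb D\cA_\tau)^K[2d_\cE].
\]

By Theorem \ref{A}, the stalks of $\cA_\tau$ are bounded and admissible. Hence $\cA_\tau$ is reflexive \cite[V.6.2]{FS}, and $i_\cE^!\cA_\tau=\mathbb D(i_\cE^*\mathbb D\cA_\tau)$. On $\Bun_n^\cE$, the functor $\mathbb D$ is the smooth dual, twisted by a character and shifted by $[-2d_\cE]$. So $(i_\cE^!\cA_\tau)^K$ is the double dual of $C_\tau(\cV_\bullet,0)^K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We show that $\cA_\tau=\IC_\cB$. A path $\gamma\in\Gamma_\tau(\cE)$ is concave over each edge of $\HN(\cB)$ and lies on or above its vertices. Thus
\[\HN(\cB)\leq\gamma\leq\HN(\cE).\]
By Theorem \ref{A}, the complex $\cA_\tau$ is therefore supported on the closure of $\Bun_n^\cB$, and equals $\Lambda$ on $\Bun_n^\cB$.

Let $\cE\not\simeq\cB$ lie in the closure. The only concave rearrangement of $\HN(\cE)$ is $\HN(\cE)$ itself, so no rearrangement equals $\HN(\cB)$. Note that $d_\cE-d_\cB$ is twice the area between $\HN(\cB)$ and $\HN(\cE)$.

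\smallskip\noindent\emph{Stalks.}
Let $\gamma\in\Gamma_\tau(\cE)$, and let $A>0$ be the area between $\HN(\cB)$ and $\gamma$. This region is a union of simple lattice polygons. In each of them the lower boundary is concave, so the upper boundary is not a single line segment. The boundary therefore contains the following distinct lattice points: the two ends, a vertex of $\gamma$ between them, and the marked points strictly below $\gamma$. By Pick's formula, twice the area of the polygon is at least the number of boundary lattice points minus $2$. Summing over the polygons gives $2A>s(\gamma)$. The contribution of $\gamma$ thus lies in degrees at most
\[2a(\gamma)+s(\gamma)<2a(\gamma)+2A=d_\cE-d_\cB.\]

\noindent\emph{Costalks.}
List the semistable pieces $\cV_j$ of $\cE$ in order of increasing slope. A path $\gamma\in\Gamma_\tau(\cV_\bullet)$ is now convex between consecutive contact points, and these lie on the concave polygon $\HN(\cB)$. So $\gamma\leq\HN(\cB)$, and $\gamma\neq\HN(\cB)$. By Proposition \ref{paths} and \eqref{area} we have $D=-a(\gamma)$. Hence $\gamma$ contributes to $C_\tau(\cV_\bullet,0)$ only in degrees at least $2a(\gamma)>d_\cE-d_\cB$. By Lemma \ref{costalk}, this proves the second condition in \eqref{ICcond}.
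\end{proof}

\begin{remark}
In the last step no marked point can lie strictly below $\gamma$, so $s(\gamma)=0$. Thus all costalks of $\IC_\cB$ are concentrated in even degrees, although the stalks in general are not.
\end{remark}

\subsection{Newton strata in Grassmannians}$ $

Let $C$ be the residue field at $\infty$. Consider the stack of inclusions $\cE'\subset\cE$ of rank $n$ bundles such that $\cE/\cE'$ is a rank $e$ locally free quotient of $\cE|_\infty$. Its projections $h'$ and $h$ to $\Bun_n$, given by $\cE'$ and $\cE$, are Grassmannian bundles. The stack $[\Gr/J]$ of \S\ref{overview} is open in it, which explains why $[\Gr/J]\to\Bun_n$ is cohomologically smooth. Put $T_e=Rh_*h'^*$. Then $IH^*(\Gr^{\geq\cB})$ is the cohomology of the stalk of $T_e\IC_\cB$ at $\cV$.

We need a sheaf-theoretic version of Jiang's formula for Quot schemes \cite{Jia}. Let $A$ and $B$ be $C$-vector spaces with $\dim B-\dim A=m\geq0$. Over $\Hom(A,B)$, let $p_e$ be the family of Grassmannians of $e$-dimensional quotients of the cokernel. Let $p'_a$ be the family of Grassmannians of $a$-dimensional subspaces of the kernel.

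\begin{lemma}\label{quot}
There is a $\GL(A)\times\GL(B)$-equivariant isomorphism
\[
Rp_{e*}\Lambda\simeq\bigoplus_aH^*(\Gr(e-a,\mathbb C^m))\otimes Rp'_{a*}\Lambda\,[-2a(m-e+a)].
\]
\end{lemma}

\begin{proof}
The sources of $p_e$ and $p_a'$ are vector bundles over Grassmannians, so they are smooth. Both maps are proper, and their fibers have only even cohomology. The stabilizers on $\Hom(A,B)$ are connected, and their reductive quotients are products of general linear groups. Hence both sides are equivariant parity complexes in the sense of \cite{JMW}.

By \cite[Theorem 2.12]{JMW}, an indecomposable parity complex here is supported on an orbit closure, has rank one on that orbit, and is determined up to shift by the orbit. A parity complex is therefore determined by the graded dimensions of its stalks. At a map with kernel of dimension $t$, the two sides agree by the Vandermonde identity for Gaussian binomial coefficients:
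\[
\binom{m+t}{e}_{\!z}=\sum_a z^{a(m-e+a)}\binom{m}{e-a}_{\!z}\binom{t}{a}_{\!z}.\qedhere
\]
\end{proof}

For $\lambda\in\Z^k$, let $\tau+\lambda$ be the type with entries $v_i+(0,\lambda_i)$. The next statement is an analogue of the Hecke property of compactified Eisenstein series \cite{Lau,BG}.

\begin{prop}\label{hecke}
For every strict type $\tau$ we have
\[
T_e\cA_\tau\simeq\bigoplus_\lambda\cA_{\tau+\lambda}\otimes H^*\Big(\prod_i\Gr(\lambda_i,\mathbb C^{n_i})\Big)\Big[-2\sum_{i<j}\lambda_i(n_j-\lambda_j)\Big],
\]
where $\lambda$ runs over the sequences with $0\leq\lambda_i\leq n_i$ and $\sum\lambda_i=e$.
\end{prop}

\begin{proof}
We use induction on $k$. The case $k=1$ is Lemma \ref{quot} with $A=0$.

In general, $T_e\cA_\tau$ is the direct image of $\Lambda$ from the stack of chains $\cE_1\subset\dots\subset\cE_k\subset\cE$ in which $\cE/\cE_k$ is a rank $e$ quotient of $\cE|_\infty$. Let $Z$ be the stack obtained by forgetting $\cE_k$. On $Z$ we have the map $\alpha:\cE_{k-1}|_\infty\to\cE|_\infty$, and choosing $\cE_k$ amounts to choosing a rank $e$ quotient of its cokernel. So the forgetful map is a pullback of $p_e$, with $m=n_k$.

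A rank $a$ subspace of $\ker\alpha$ is the same as a bundle $\cE^+$ with $\cE_{k-1}\subset\cE^+\subset\cE$ such that $\cE^+/\cE_{k-1}$ is a rank $a$ quotient of $\cE^+|_\infty$. So the pullback of $p_a'$ to $Z$ classifies chains
\[\cE_1\subset\dots\subset\cE_{k-1}\subset\cE^+\subset\cE.\]
The direct image of $\Lambda$ from this stack to the stack of pairs $\cE^+\subset\cE$ is the pullback of $T_a\cA_{(v_1,\dots,v_{k-1})}$. We decompose it by induction, as a sum over $(\lambda_1,\dots,\lambda_{k-1})$ with sum $a$. Put $\lambda_k=e-a$. Pushing forward to $\Bun_n$ turns the sheaf indexed by $(\lambda_1,\dots,\lambda_{k-1})$ into $\cA_{\tau+\lambda}$.

The result now follows from Lemma \ref{quot} and proper base change, since $a(m-e+a)=\sum_{i<k}\lambda_i(n_k-\lambda_k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We showed that $\IC_\cB=\cA_\tau$. Take the stalk at $\cV$ in Proposition \ref{hecke}. As $\cV$ is semistable, the only rearrangement of $\HN(\cV)$ is the line of slope $\mu$. By Theorem \ref{A}, the stalk of $\cA_{\tau+\lambda}$ at $\cV$ vanishes unless $d_i+\lambda_1+\dots+\lambda_i\leq r_i\mu$ for all $i$. In that case its cohomology is $C^\infty(J/P_\lambda,\Lambda)\otimes(\Lambda\oplus\Lambda[-1])^{\otimes s(\lambda)}$. This is the stated formula.
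\end{proof}

\end{document}
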